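\documentclass[12pt, reqno]{amsart}

\usepackage[a4paper, centering, total={170mm,240mm}]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\cb{\mathrm{cb}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Ts}{\textup{(T${}^*$)}}
\newcommand{\Tub}{\textup{(T${}_{ub}$)}}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{cor}[prop]{\bf Corollary}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{rmk}[prop]{\it Remark}
\newtheorem{defi}[prop]{\bf Definition}

\begin{document}

\title{Property (T${}^*$) for noncommutative universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every finitely generated ring $R$ and every $n\geq 3$, the groups $\St_n(R)$ and $\EL_n(R)$ have property (T${}^*$) of Haagerup, Knudby and de Laat: the invariant mean on their Herz--Schur multipliers is weak*-continuous. This extends the theorem of Ershov and Jaikin-Zapirain from unitary representations to all Herz--Schur multipliers. It follows that these groups have property (T) for uniformly bounded representations, with an exponential rate that does not depend on the bound, and that, for an arbitrary ring $R$, the group $\EL_n(R)$ has the approximation property of Haagerup and Kraus if and only if $R$ is locally finite. We also treat simply laced Chevalley groups over commutative rings. As a first step, we introduce a relative property (T${}^*$), answering a question of Dumas and Vergara, and show that it is equivalent to relative property (T) for countable semidirect products with abelian kernel.
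\end{abstract}

\maketitle

\section{Introduction}

Kazhdan \cite{Kaz} obtained the first infinite discrete groups with property (T) by viewing them as lattices in algebraic groups over local fields. The work of Shalom \cite{Sha} and Kassabov \cite{Kas} showed that this rigidity can also be explained by relations between elementary matrices. This approach culminated in the theorem of Ershov and Jaikin-Zapirain \cite{ErsJai}: for every finitely generated ring $R$ and every $n\geq 3$, the elementary group $\EL_n(R)$ and the Steinberg group $\St_n(R)$ have property (T). All rings in this paper are associative and unital. The groups $\SL_n(\Z[t_1,\ldots,t_d])$ are known as universal lattices, and the groups $\EL_n(\Z\langle t_1,\ldots,t_d\rangle)$ as noncommutative universal lattices.

Higher rank lattices are rigid in much stronger senses than (T). Our aim is to show that one of these stronger properties also holds over every finitely generated ring.

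For a locally compact group $G$, let $M_0A(G)$ be the space of Herz--Schur multipliers of $G$, with norm $\|\cdot\|_\cb$. It is a dual space, it contains the coefficients of all uniformly bounded representations on Hilbert spaces, and it has exactly one invariant mean $m$. Following Haagerup, Knudby and de Laat \cite{HaKndL}, we say that $G$ has property \Ts{} if $m$ is weak*-continuous. This implies property (T) for all uniformly bounded representations, denoted by \Tub; see \cite{DumVer, Ver}. For noncompact groups, it also rules out the approximation property (AP) of Haagerup and Kraus \cite{HaaKra}. In particular, it fails for $\operatorname{Sp}(n,1)$ and for all infinite hyperbolic groups.

Building on \cite{LafdlS}, property \Ts{} was established in \cite{HaKndL} for connected simple Lie groups of higher rank with finite centre. Higher rank lattices are covered by the work of de la Salle on two-step representations \cite{dlS}, and related results for $\tilde{A}_2$-lattices appear in \cite{LedlSWi}. These arguments take place in an ambient locally compact group or building, and nothing of the sort is available for a general ring. Our main result is the following.

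\begin{thm}\label{Thm_main}
Let $R$ be a finitely generated ring, $n\geq 3$, and let $G$ be a quotient of $\St_n(R)$, for instance $\EL_n(R)$. Then $G$ has property \Ts. More precisely, given a word metric on $G$, there are $C>0$, $\rho<1$, and probability measures $\nu_k$ supported in the ball of radius $Ck$, such that
\begin{align}\label{main_est}
	\Big|\sum_{g\in G}\nu_k(g)\varphi(g)-m(\varphi)\Big|\leq 3\rho^k\|\varphi\|_\cb
\end{align}
for all $\varphi\in M_0A(G)$ and $k\geq 1$.
\end{thm}

For a uniformly bounded representation $\pi$ on a Hilbert space, write $|\pi|=\sup_g\|\pi(g)\|$, and let $p_\pi$ be the equivariant projection onto the invariant vectors.

\begin{cor}\label{Cor_ub}
With the notation of Theorem \ref{Thm_main}, every uniformly bounded representation $\pi$ of $G$ satisfies
\begin{align*}
	\|\pi(\nu_k)-p_\pi\|\leq 3|\pi|^2\rho^k.
\end{align*}
In particular, $G$ has property \Tub.
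\end{cor}

\begin{rmk}
For commutative $R$, property \Tub{} follows from the fixed point theorems of Mimura \cite{Mim} and Oppenheim \cite{Opp2}. Their proofs use the uniform convexity of a space on which the group acts, and this tool is not available for multipliers. Notice that neither $\nu_k$ nor $\rho$ depends on $|\pi|$ in Corollary \ref{Cor_ub}.
\end{rmk}

Lafforgue and de la Salle \cite{LafdlS} proved that $\SL_3(\Z)$ and $\SL_3(\F_p[t])$ do not have the AP. Theorem \ref{Thm_main} settles the same question over all rings, including those that contain neither $\Z$ nor $\F_p[t]$. It also provides groups with \Ts{} that are very different from lattices.

\begin{cor}\label{Cor_AP}
Let $R$ be any ring and $n\geq 3$. The discrete group $\EL_n(R)$ has the AP if and only if every finitely generated subring of $R$ is finite.
\end{cor}

\begin{cor}\label{Cor_ex}
There is an infinite, finitely generated, residually finite torsion group with property \Ts. Moreover, every countable group embeds in a finitely generated group with property \Ts.
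\end{cor}

Our starting point is the recent work of Dumas and Vergara \cite{DumVer}. They proved that relative property (T) implies relative property \Tub{} for pairs $(L\ltimes A,A)$ with $A$ abelian, and asked for a relative version of \Ts{} satisfying items (i) and (ii) below \cite[Question 1.5]{DumVer}. They also expected such a property to satisfy (iii). We propose one in Definition \ref{Def_rel}.

\begin{prop}\label{Prop_rel}
Let $G$ be a locally compact group and $H$ a closed subgroup.
\begin{itemize}
	\item[(i)] The pair $(G,G)$ has relative property \Ts{} if and only if $G$ has property \Ts.
	\item[(ii)] If $(G,H)$ has relative property \Ts, then it has relative property \Tub.
	\item[(iii)] If $H$ is normal, then $G$ has property \Ts{} if and only if $G/H$ has property \Ts{} and $(G,H)$ has relative property \Ts.
\end{itemize}
\end{prop}

For countable groups, the next result strengthens \cite[Theorem 1.7]{DumVer}.

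\begin{thm}\label{Thm_rel}
Let $G=L\ltimes A$ be a countable group, with $A$ abelian. Then $(G,A)$ has relative property \textup{(T)} if and only if it has relative property \Ts.
\end{thm}

The main difficulty is to pass from this relative statement to a global one. We have no bounded generation at our disposal. Moreover, a multiplier $\varphi$ only gives a Hilbert space factorisation of $\varphi(xy)$, and not of $\varphi(xyz)$, so spectral estimates cannot be iterated. We proceed as follows, where $A^+$ and $A^-$ are the subgroups of $\St_n(R)$ given by the last column and the last row.
\begin{enumerate}
	\item By a quantitative form of Theorem \ref{Thm_rel}, after convolution with finitely supported measures, a multiplier can be averaged over $A^-$ and then over $A^+$ at an exponentially small cost.
	\item These two averages make every multiplier continuous along each root subgroup, for the profinite topology of $R$.
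	\item A multiplier with this continuity property is a coefficient of a \emph{unitary} representation. This step uses the stability of $K_2$ over the profinite completion of $R$.
\end{enumerate}
The theorem of Ershov and Jaikin-Zapirain then applies. The same method gives the following strengthening of the simply laced case of \cite[Theorem 1.1]{ErJaKa}.

\begin{thm}\label{Thm_ADE}
Let $\Phi$ be an irreducible, simply laced root system of rank at least $2$, and $R$ a finitely generated commutative ring. Then the Steinberg group $\St_\Phi(R)$ and the elementary Chevalley group $\mathrm{E}_\Phi(R)$ have property \Ts.
\end{thm}

\begin{rmk}
Our proofs use invariant means on infinite subgroups. They do not apply to representations with small exponential growth, and we make no claim about Lafforgue's strong property \textup{(T)}.
\end{rmk}

Section \ref{sec:prelim} collects the background and the results that we quote. Relative property \Ts{} is studied in Section \ref{sec:rel}, where we prove Proposition \ref{Prop_rel} and Theorem \ref{Thm_rel}. Steps (2) and (3) are carried out in Sections \ref{sec:roots} and \ref{sec:unit}. Theorem \ref{Thm_main} and its corollaries are proved in Section \ref{sec:main}, and Theorem \ref{Thm_ADE} in Section \ref{sec:ADE}.

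\section{Preliminaries}\label{sec:prelim}

\subsection{Herz--Schur multipliers}
Let $G$ be a locally compact group. A continuous function $\varphi$ on $G$ belongs to $M_0A(G)$ if there are a Hilbert space $\mathcal{H}$ and bounded maps $\xi,\eta:G\to\mathcal{H}$ such that
\begin{align}\label{fact}
	\varphi(xy)=\langle\xi(y),\eta(x)\rangle,\quad\forall x,y\in G.
\end{align}
The norm $\|\varphi\|_\cb$ is the least possible value of $\|\xi\|_\infty\|\eta\|_\infty$. It is invariant under translations and inversion, it is lower semicontinuous for pointwise convergence, and it does not increase under composition with a homomorphism. A coefficient $\langle\pi(\cdot)\xi,\eta\rangle$ of a uniformly bounded representation has norm at most $|\pi|^2\|\xi\|\|\eta\|$. In particular, $M_0A(G)$ contains the space $B(G)=C^*(G)^*$ of coefficients of unitary representations. When $G$ is amenable, these two spaces coincide isometrically. We refer to \cite{Pis} for these facts.

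We write $\langle\varphi,\nu\rangle=\int\varphi\,d\nu$. The predual of $M_0A(G)$ is the completion of $L^1(G)$ for the norm $\sup\{|\langle\varphi,f\rangle| : \|\varphi\|_\cb\leq 1\}$. Every multiplier is weakly almost periodic, hence uniformly continuous, and $m=m_G$ is the restriction of the unique invariant mean on the weakly almost periodic functions; see \cite[\S 3]{HaKndL}. This mean is two-sided invariant.

\subsection{Averaging over subgroups}
We let $G$ act on functions by $(g\varphi)(x)=\varphi(xg)$. For a probability measure $\nu$, we set $\nu\varphi=\int g\varphi\,d\nu(g)$, and we denote convolution powers by $\nu^k$. For a closed subgroup $H$, let $C_H(\varphi)$ be the uniformly closed convex hull of the orbit $H\varphi$.

\begin{lem}\label{Lem_P}
For every $\varphi\in M_0A(G)$, the set $C_H(\varphi)$ contains a unique $H$-invariant function, namely
\begin{align}\label{def_P}
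	(P_H\varphi)(x)=m_H\big(h\mapsto\varphi(xh)\big).
\end{align}
The operator $P_H$ is contractive for $\|\cdot\|_\infty$ and $\|\cdot\|_\cb$, satisfies $m\circ P_H=m$, and commutes with the normaliser of $H$. If $K\leq H$, then $P_HP_K=P_H$. If $G$ is discrete and $K$ normalises $H$, then $P_HP_K=P_KP_H=P_{HK}$.
\end{lem}
\begin{proof}
The set $C_H(\varphi)$ is weakly compact by Krein's theorem, so it contains an invariant function by the Ryll-Nardzewski theorem. The right hand side of \eqref{def_P} does not change when $\varphi$ is replaced by an element of $C_H(\varphi)$. This gives \eqref{def_P} and uniqueness, from which the other assertions follow. For the last one, observe that $P_HP_K\varphi$ and $P_KP_H\varphi$ are both $HK$-invariant elements of $C_{HK}(\varphi)$.
\end{proof}

In particular, $P_H$ preserves every $H$-invariant subspace of $M_0A(G)$ that is closed in $M_0A(G)$ for the uniform norm.

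\subsection{Spectral gap}
A pair $(G,H)$ has relative property (T) if every unitary representation of $G$ with almost invariant vectors has a nonzero $H$-invariant vector. Relative property \Tub{} is defined in the same way, using uniformly bounded representations on Hilbert spaces.

Assume that $G$ is countable and $(G,H)$ has relative property (T). Then there are a finite set $F$ and $\varepsilon>0$ such that, in every unitary representation $\pi$ without nonzero $H$-invariant vectors, each unit vector is moved at least $\varepsilon$ by an element of $F$. One can choose $F$ inside any given generating set. Define
\begin{align}\label{def_mu}
	\mu_F=\frac{1}{4|F|}\sum_{t\in F}(2\delta_e+\delta_t+\delta_{t^{-1}}).
\end{align}
Since $1-\pi(\mu_F)=\frac{1}{4|F|}\sum_t(1-\pi(t))^*(1-\pi(t))$, all these representations satisfy
\begin{align}\label{gap}
	0\leq\pi(\mu_F)\leq 1-\frac{\varepsilon^2}{4|F|}.
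\end{align}
When $H=G$, it follows that there is $\rho<1$ such that
\begin{align}\label{gap_B}
	\|\mu_F^k\psi-m(\psi)\|_\infty\leq\rho^k\|\psi\|_{B(G)},\quad\forall\psi\in B(G),\ \forall k\geq 1.
\end{align}

\subsection{Steinberg groups}
We write $[g,h]=ghg^{-1}h^{-1}$. For $n\geq 3$, the group $\St_n(R)$ has generators $x_{ij}(r)$, where $1\leq i\neq j\leq n$ and $r\in R$, and relations
\begin{align*}
	x_{ij}(r)x_{ij}(s)&=x_{ij}(r+s),\\
	[x_{ij}(r),x_{jk}(s)]&=x_{ik}(rs)\quad\text{if } i\neq k,\\
	[x_{ij}(r),x_{kl}(s)]&=e\quad\text{if } j\neq k \text{ and } i\neq l.
\end{align*}
It is finitely generated when $R$ is. Sending $x_{ij}(r)$ to the elementary matrix $e_{ij}(r)$ defines a homomorphism onto $\EL_n(R)\leq\GL_n(R)$. We will use \cite[Theorem 6.2]{ErsJai} and \cite[\S 2]{Kas}, which we now state.

\begin{thm}[Ershov--Jaikin-Zapirain]\label{Thm_EJ}
For every finitely generated ring $R$ and $n\geq 3$, the group $\St_n(R)$ has property \textup{(T)}.
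\end{thm}

\begin{thm}[Kassabov]\label{Thm_Kas}
For every finitely generated ring $R$ and $d\geq 2$, the pair $(\EL_d(R)\ltimes R^d,R^d)$ has relative property \textup{(T)}.
\end{thm}

A ring $S$ has stable rank one if, whenever $Sa+Sb=S$, there is $t\in S$ such that $a+tb$ is invertible. Let $\St(S)$ be the direct limit of the groups $\St_n(S)$. For every ring $S$, the kernel of $\St(S)\to\GL(S)$ is central; see \cite[Theorem 5.1]{Mil}. The following is a special case of the stability theorem for $K_2$ proved in \cite{SusTul}.

\begin{thm}[Suslin--Tulenbaev]\label{Thm_ST}
If $S$ has stable rank one and $n\geq 3$, then the natural map $\St_n(S)\to\St(S)$ is injective.
\end{thm}

\subsection{Ideals of finite index}
Let $R$ be a finitely generated ring, and let $\mathcal{I}$ be the set of its two-sided ideals of finite index, directed by reverse inclusion. The profinite completion $\bar{R}=\varprojlim_{I\in\mathcal{I}}R/I$ is a compact ring in which the image of $R$ is dense. The next two facts are well known.

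\begin{lem}\label{Lem_ring}
The ring $\bar{R}$ has stable rank one. If $I,J\in\mathcal{I}$, then $IJ\in\mathcal{I}$.
\end{lem}
\begin{proof}
Finite rings have stable rank one \cite{Bas}. Hence, if $\bar{R}a+\bar{R}b=\bar{R}$, the sets of those $t\in\bar{R}$ for which $a+tb$ is invertible in $R/I$ form a decreasing net of nonempty closed sets. For $t$ in their intersection, $a+tb$ is invertible.

For the second assertion, let $K=I\cap J$. Fix a finite generating set $X$ of $R$ and a set $T$ of representatives of $R/K$, and let $[u]\in T$ be the representative of $u$. Let $K'\subseteq K$ be the right ideal generated by the elements $u-[u]$, for $u\in\{1\}\cup(T+T)\cup TX$. The image of $T$ in $R/K'$ is finite, contains $1$, and is stable under addition and right multiplication by $X$. It is therefore all of $R/K'$, and so $K'=K$. Thus $K/K^2$ is a finitely generated module over the finite ring $R/K$. Hence $K^2$ has finite index, and $K^2\subseteq IJ$.
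\end{proof}

\section{Relative property \texorpdfstring{(T${}^*$)}{(T*)}}\label{sec:rel}

In this section, we define relative property \Ts{} and prove Proposition \ref{Prop_rel} and Theorem \ref{Thm_rel}. Let $H$ be a closed subgroup of a locally compact group $G$. In analogy with the class $\mathcal{R}_c(G,H)$ of \cite{DumVer}, consider the translation invariant space
\begin{align*}
	\mathcal{M}(G,H)=\{\varphi\in M_0A(G)\ \mid\ P_H(g\varphi)=m(\varphi)\text{ for all }g\in G\}.
\end{align*}
Let $Q(G,H)$ be the Hausdorff completion of $L^1(G)$ for the seminorm
\begin{align*}
	f\mapsto\sup\{|\langle\varphi,f\rangle|\ \mid\ \varphi\in\mathcal{M}(G,H),\ \|\varphi\|_\cb\leq 1\},
\end{align*}
and put $M_0A(G,H)=Q(G,H)^*$. By the bipolar theorem, the unit ball of $M_0A(G,H)$ is the $\sigma(L^\infty,L^1)$-closure of the unit ball of $\mathcal{M}(G,H)$. In particular, $M_0A(G,H)\subseteq M_0A(G)$.

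\begin{defi}\label{Def_rel}
The pair $(G,H)$ has relative property \Ts{} if the invariant mean on $M_0A(G,H)$ is weak*-continuous, that is, if it belongs to $Q(G,H)$.
\end{defi}

\subsection{Proof of Proposition \ref{Prop_rel}}
We first reformulate the definition.

\begin{lem}\label{Lem_crit}
The pair $(G,H)$ has relative property \Ts{} if and only if, for every $\varepsilon>0$, there is a probability measure $\nu\in L^1(G)$ such that
\begin{align}\label{crit}
	\|\nu\varphi-m(\varphi)\|_\infty\leq\varepsilon\|\varphi\|_\cb,\quad\forall\varphi\in\mathcal{M}(G,H).
\end{align}
\end{lem}
\begin{proof}
Every mean is a pointwise limit of probability measures in $L^1(G)$. If $m\in Q(G,H)$, then Mazur's theorem shows that $m$ is a norm limit of such measures. Applying this to the left translates of $\varphi$ gives \eqref{crit}.

Conversely, \eqref{crit} implies that $|\nu\varphi(x)-\langle\varphi,\nu\rangle|\leq 2\varepsilon$ for all $x\in G$ and all $\varphi$ in the unit ball of $\mathcal{M}(G,H)$. This inequality passes to the unit ball of $M_0A(G,H)$. Taking the mean in $x$, we see that $m$ is within $2\varepsilon$ of $\nu$ in $M_0A(G,H)^*$. Thus $m\in Q(G,H)$.
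\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_rel}]
Item (i) holds because $\mathcal{M}(G,G)=M_0A(G)$.

(ii) Let $\pi$ be uniformly bounded, without nonzero $H$-invariant vectors. By the Ryll-Nardzewski theorem, the closed convex hull of every $H$-orbit contains $0$. Hence every coefficient $\varphi$ of $\pi$ satisfies $P_H\varphi=0$, so it has mean zero and belongs to $\mathcal{M}(G,H)$. By \eqref{crit}, $\|\pi(\nu)\|\leq\varepsilon|\pi|^2$. For small $\varepsilon$, this rules out almost invariant vectors.

(iii) Property \Ts{} passes to quotients by \cite[Proposition 5.9]{HaKndL}, and it implies the relative property by Lemma \ref{Lem_crit}. For the converse, take $\nu_1$ satisfying \eqref{crit}, and a probability measure $\nu_2\in L^1(G)$ whose image satisfies \eqref{crit} for $(G/H,G/H)$. Let $\|\varphi\|_\cb\leq 1$. Since $P_H$ commutes with $G$, the function $\varphi-P_H\varphi$ belongs to $\mathcal{M}(G,H)$ and has mean zero. On the other hand, $\nu_1P_H\varphi$ is a multiplier of $G/H$ of norm at most $1$ and mean $m(\varphi)$. Therefore
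\begin{align*}
	\|\nu_2\nu_1\varphi-m(\varphi)\|_\infty\leq\|\nu_1(\varphi-P_H\varphi)\|_\infty+\|\nu_2\nu_1P_H\varphi-m(\varphi)\|_\infty\leq 3\varepsilon,
\end{align*}
and Lemma \ref{Lem_crit} shows that $G$ has property \Ts.
\end{proof}

\subsection{Proof of Theorem \ref{Thm_rel}}
Let $G=L\ltimes A$ be countable, with $A$ abelian. The group $L$ acts on the Pontryagin dual $\hat{A}$ by $(h\chi)(a)=\chi(h^{-1}ah)$. For a finitely supported function $f$ on $A$, put $\hat{f}(\chi)=\sum_af(a)\chi(a)$.

The next lemma dominates a multiplier by a coefficient of a Koopman representation. Averaging a factorisation over an amenable normal subgroup is an idea of Ozawa \cite{Oza}, and complex measures on $\hat{A}$ play a similar role in \cite[\S 4]{DumVer}.

\begin{lem}\label{Lem_dom}
Let $\varphi\in M_0A(G)$ with $\|\varphi\|_\cb\leq 1$. There are a finite $L$-quasi-invariant measure $\lambda$ on $\hat{A}$, nonnegative functions $p,q$ in the unit ball of $L^2(\lambda)$, and functions $D_h\in L^1(\lambda)$, such that
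\begin{align}\label{dom}
	\varphi(ah)=\int\chi(a)D_h(\chi)\,d\lambda(\chi)\qquad\text{and}\qquad
	\Big(\int w|D_h|\,d\lambda\Big)^2\leq\int w^2\,p\cdot\kappa(h)q\,d\lambda
\end{align}
for all $a\in A$, $h\in L$, and all bounded Borel functions $w\geq 0$. Here $\kappa$ is the Koopman representation of $L$ on $L^2(\lambda)$.
\end{lem}
\begin{proof}
Take $\xi,\eta$ as in \eqref{fact}, both bounded by $1$. For $g\in G$ and $a,b\in A$, we have $\varphi(ag)=\langle\xi(b^{-1}g),\eta(ab)\rangle$. Hence, for every finitely supported $f$,
\begin{align*}
	\Big|\sum_af(a)\varphi(ag)\Big|^2\leq\sum_{a,a'}\overline{f(a)}f(a')\langle\eta(ab),\eta(a'b)\rangle.
\end{align*}
Fix an invariant mean on $\ell^\infty(A)$, and let $\omega(a)$ be the mean of $b\mapsto\langle\eta(b),\eta(ab)\rangle$. The mean in $b$ of the right hand side is $\sum\overline{f(a)}f(a')\omega(a^{-1}a')$. Thus $\omega$ is positive definite, and $\omega(a)=\int\chi(a)\,d\alpha(\chi)$ for a positive measure $\alpha$ of mass at most $1$. We obtain
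\begin{align*}
	\Big|\sum_af(a)\varphi(ag)\Big|\leq\|\hat{f}\|_{L^2(\alpha)},
\end{align*}
where $\alpha$ does not depend on $g$. So there is $u_g$ in the unit ball of $L^2(\alpha)$ such that $\varphi(ag)=\int\chi(a)u_g\,d\alpha$. Applying this to $x\mapsto\varphi(x^{-1})$, we also find a positive measure $\beta$ of mass at most $1$, and $v_g$ in the unit ball of $L^2(\beta)$, such that $\varphi(ga)=\int\chi(a)v_g\,d\beta$. Since $ah=h(h^{-1}ah)$, the measures $u_h\alpha$ and $h_*(v_h\beta)$ have the same Fourier coefficients, and so they are equal.

As $L$ is countable, there is a finite quasi-invariant measure $\lambda$ with $\alpha,\beta\ll\lambda$. Let $p^2$, $q^2$ and $D_h$ be the densities of $\alpha$, $\beta$ and $u_h\alpha$. The density of $h_*\beta$ is $(\kappa(h)q)^2$. The two descriptions of $D_h\lambda$ give
\begin{align*}
	|D_h|=U_h\cdot p=U_h'\cdot\kappa(h)q,
\end{align*}
where $U_h=|u_h|p$ and $U_h'=\kappa(h)(|v_h|q)$ lie in the unit ball of $L^2(\lambda)$. Therefore
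\begin{align*}
	|D_h|=(U_hU_h')^{1/2}\,(p\cdot\kappa(h)q)^{1/2}.
\end{align*}
Since $\int U_hU_h'\,d\lambda\leq 1$, the Cauchy--Schwarz inequality yields \eqref{dom}.
\end{proof}

\begin{prop}\label{Prop_rate}
Let $L_0$ be the image of $L$ in $\operatorname{Aut}(A)$, and assume that $(L_0\ltimes A,A)$ has relative property \textup{(T)}. Then there are a finitely supported probability measure $\mu$ on $L\ltimes A$ and $\rho<1$ such that
\begin{align*}
	|\langle\varphi-P_A\varphi,\mu^k\rangle|\leq\rho^k\|\varphi\|_\cb,\quad\forall\varphi\in M_0A(L\ltimes A),\ \forall k\geq 1.
\end{align*}
\end{prop}
\begin{proof}
By \eqref{gap}, there are a finite set $F\subseteq L\cup A$ and $\rho<1$ such that $\mu=\mu_F$ satisfies $\|\pi(\mu)\|\leq\rho^2$ for every unitary representation $\pi$ that factors through $L_0\ltimes A$ and has no nonzero $A$-invariant vectors.

Consider the measures $f*\delta_h$, where $h\in L$ and $f$ is a finitely supported probability measure on $A$ with $\hat{f}\geq 0$. They form a semigroup under convolution, and $\mu$ lies in its convex hull by \eqref{def_mu}. So we may write $\mu^k$ as a convex combination
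\begin{align*}
	\mu^k=\sum_ic_i\,f_i*\delta_{h_i},\qquad 0\leq\hat{f}_i\leq 1.
\end{align*}
Let $\|\varphi\|_\cb\leq 1$, apply Lemma \ref{Lem_dom}, and put $Y=\hat{A}\setminus\{1\}$. The mean of the Fourier transform of a measure on $\hat{A}$ is its mass at $1$. Hence
\begin{align*}
	(\varphi-P_A\varphi)(ah)=\int_Y\chi(a)D_h(\chi)\,d\lambda(\chi).
\end{align*}
The formula $(\pi(ah)\zeta)(\chi)=\chi(a)(\kappa(h)\zeta)(\chi)$ defines a unitary representation on $L^2(Y,\lambda)$. It factors through $L_0\ltimes A$ and has no nonzero $A$-invariant vectors. Using convexity, \eqref{dom}, and the inequality $\hat{f}_i^2\leq\hat{f}_i$, we get
\begin{align*}
	|\langle\varphi-P_A\varphi,\mu^k\rangle|^2&\leq\sum_ic_i\Big(\int_Y\hat{f}_i|D_{h_i}|\,d\lambda\Big)^2\\
	&\leq\sum_ic_i\int_Y\hat{f}_i\,p\cdot\kappa(h_i)q\,d\lambda\\
	&=\langle\pi(\mu)^k1_Yq,1_Yp\rangle\leq\rho^{2k}.\qedhere
\end{align*}
\end{proof}

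\begin{proof}[Proof of Theorem \ref{Thm_rel}]
One direction follows from Proposition \ref{Prop_rel}(ii). If $(G,A)$ has relative property (T), then so does its quotient $(L_0\ltimes A,A)$. Proposition \ref{Prop_rate}, applied to the left translates of $\varphi\in\mathcal{M}(G,A)$, gives \eqref{crit} with $\nu=\mu^k$ and $\varepsilon=\rho^k$.
\end{proof}

\section{Averaging over root subgroups}\label{sec:roots}

In this section and the next one, $R$ is a finitely generated ring, $n\geq 3$, and $G=\St_n(R)$. For $I\in\mathcal{I}$, let $P_{ij}^I$ be the averaging operator of the subgroup $x_{ij}(I)$. Define
\begin{align*}
	V_{ij}=\Big\{\varphi\in M_0A(G)\ \Big|\ \lim_{I\in\mathcal{I}}\,\sup_{r\in I}\|x_{ij}(r)\varphi-\varphi\|_\infty=0\Big\},\qquad V=\bigcap_{i\neq j}V_{ij}.
\end{align*}
These subspaces are closed in $M_0A(G)$ for the uniform norm. The range of $P_{ij}^I$ is contained in $V_{ij}$, and $P_{ij}^I\varphi\to\varphi$ uniformly along $\mathcal{I}$ for every $\varphi\in V_{ij}$.

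Let $A^+$ and $A^-$ be the abelian subgroups generated by $\bigcup_{i<n}x_{in}(R)$ and $\bigcup_{i<n}x_{ni}(R)$ respectively. The goal of this section is the following.

\begin{prop}\label{Prop_V}
For every $\varphi\in M_0A(G)$, the function $P_{A^+}P_{A^-}\varphi$ belongs to $V$.
\end{prop}

We begin with Heisenberg subgroups. The orthogonality argument below is a variant of the angle estimate in \cite[\S 4]{ErsJai}. Products of averages over such subgroups are also central in Oppenheim's work \cite{Opp1}. For distinct $i,j,k$, put $W_{ijk}=V_{ij}\cap V_{jk}\cap V_{ik}$.

\begin{lem}\label{Lem_Heis}
For every $I\in\mathcal{I}$, the ranges of $P_{ij}^IP_{jk}^I$ and $P_{jk}^IP_{ij}^I$ are contained in $W_{ijk}$.
\end{lem}
\begin{proof}
Let $N$ be the nilpotent group generated by $x_{ij}(R)$ and $x_{jk}(R)$, and fix an integer $d\geq 1$. Since $R$ is finitely generated, it has finitely many right modules of cardinality at most $d\,|R/I|$, up to isomorphism. The intersection $J_0$ of their annihilators belongs to $\mathcal{I}$. By Lemma \ref{Lem_ring}, so does $J=J_0I\subseteq I$.

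Let $\pi$ be a unitary representation of $N$ on a separable Hilbert space, and let $p$ and $q$ be the orthogonal projections onto the vectors fixed by $x_{ij}(I)$ and $x_{jk}(I)$. We claim that
\begin{align}\label{Heis}
	\|(\pi(g)-1)pq\|\leq\frac{2}{\sqrt{d}}\quad\text{and}\quad\|(\pi(g)-1)qp\|\leq\frac{2}{\sqrt{d}}
\end{align}
for all $g\in x_{ij}(J)\cup x_{jk}(J)\cup x_{ik}(J)$. Disintegrating $\pi$ over the central subgroup $x_{ik}(R)$, we may assume that $\pi(x_{ik}(r))=\chi(r)$ for a character $\chi$ of $(R,+)$. Consider the right ideal
\begin{align*}
	K=\{a\in I\ \mid\ \chi(ab)=1\text{ for all }b\in I\}.
\end{align*}
If $|I/K|\leq d$, then $J_0\subseteq K$, and so $\chi$ is trivial on $J$. Then $x_{ik}(J)$ acts trivially, while $\pi(x_{ij}(J))$ and $\pi(x_{jk}(J))$ commute with $\pi(N)$. As $J\subseteq I$, both norms in \eqref{Heis} vanish.

Otherwise, choose $a_1,\ldots,a_d\in I$ distinct modulo $K$, and let $\zeta$ be in the range of $q$. For $b\in I$, the vector $\zeta_t=\pi(x_{ij}(a_t))\zeta$ is an eigenvector of $\pi(x_{jk}(b))$ with eigenvalue $\chi(-a_tb)$. Hence $\zeta_1,\ldots,\zeta_d$ are pairwise orthogonal, and
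\begin{align*}
	\|p\zeta\|=\Big\|p\Big(\frac{1}{d}\sum_t\zeta_t\Big)\Big\|\leq\frac{\|\zeta\|}{\sqrt{d}}.
\end{align*}
Thus $\|qp\|=\|pq\|\leq d^{-1/2}$, and \eqref{Heis} holds in this case too.

Now let $\|\varphi\|_\cb\leq 1$ and $x\in G$. Since $N$ is amenable, we can write $\varphi(xy)=\langle\pi(y)\xi,\eta\rangle$ for $y\in N$, with $\pi$ unitary and $\|\xi\|\|\eta\|\leq 1$. By \eqref{def_P}, the function $\psi=P_{ij}^IP_{jk}^I\varphi$ satisfies $\psi(xy)=\langle\pi(y)pq\xi,\eta\rangle$. The ideal $J$ does not depend on $x$, so $\|g\psi-\psi\|_\infty\leq 2d^{-1/2}$ for all $g$ as in \eqref{Heis}. Since $d$ is arbitrary, $\psi\in W_{ijk}$. The other product is treated in the same way.
\end{proof}

\begin{lem}\label{Lem_rules}
Let $I\in\mathcal{I}$.
\begin{itemize}
	\item[(a)] For distinct $i,j,k$, we have $P_{ij}^IV_{jk}\subseteq W_{ijk}$ and $P_{jk}^IV_{ij}\subseteq W_{ijk}$.
	\item[(b)] For distinct $i,j,k$, we have $V_{ij}\cap V_{jk}\subseteq V_{ik}$.
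	\item[(c)] If $(k,l)\neq(j,i)$, then $P_{ij}^IV_{kl}\subseteq V_{kl}$.
	\item[(d)] The space $V$ is $G$-invariant. Hence $P_HV\subseteq V$ for every subgroup $H$.
\end{itemize}
\end{lem}
\begin{proof}
We will use the following consequence of the Steinberg relations. If $(k,l)\neq(j,i)$, then a conjugate of $x_{kl}(r)$ by an element of $x_{ij}(R)$ is a product of at most two generators, whose parameters lie in the ideal generated by $r$.

(a) This observation, applied inside the Heisenberg subgroup, shows that $W_{ijk}$ is invariant under $x_{ij}(R)$, and hence under $P_{ij}^I$. Let $\varphi\in V_{jk}$. For $J\in\mathcal{I}$ with $J\subseteq I$, Lemma \ref{Lem_Heis} gives
\begin{align*}
	P_{ij}^IP_{jk}^J\varphi=P_{ij}^I\big(P_{ij}^JP_{jk}^J\varphi\big)\in W_{ijk}.
\end{align*}
The left hand side converges uniformly to $P_{ij}^I\varphi$ as $J$ decreases. The second inclusion is symmetric.

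(b) If $\varphi\in V_{ij}\cap V_{jk}$, then $\varphi=\lim_IP_{ij}^I\varphi$, and we apply (a).

(c) Either $x_{ij}(R)$ commutes with $x_{kl}(R)$, and so preserves $V_{kl}$, or we are in one of the two cases of (a).

(d) Let $\varphi\in V$ and $g\in x_{ij}(R)$. By the observation above, $g\varphi\in V_{kl}$ for all $(k,l)\neq(j,i)$. Since $n\geq 3$, item (b) shows that $g\varphi\in V_{ji}$ as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_V}]
Put $\varphi'=P_{A^-}\varphi$ and $\psi=P_{A^+}\varphi'$. We first show that $\psi\in V_{ij}$ for distinct $i,j<n$. Since $\varphi'\in V_{nj}$, Lemma \ref{Lem_rules}(a) gives $P_{in}^R\varphi'\in V_{ij}$. Now $P_{A^+}$ is the product of the commuting operators $P_{kn}^R$, $k<n$, and they all preserve $V_{ij}$ by (c). So $\psi\in V_{ij}$.

For $I\in\mathcal{I}$, set $T_I=P_{12}^IP_{23}^I\cdots P_{n-2,n-1}^I$. By what we have just proved,
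\begin{align}\label{conv_T}
	\|T_I\psi-\psi\|_\infty\leq\sum_{i=1}^{n-2}\|P_{i,i+1}^I\psi-\psi\|_\infty\longrightarrow 0.
\end{align}
As $n\geq 3$, none of the pairs $(1,2),\ldots,(n-1,n),(n,1)$ is the transpose of another. Since $\varphi'\in V_{n1}$, items (c) and (b) give
\begin{align*}
	T_IP_{n-1,n}^R\varphi'\in V_{12}\cap\cdots\cap V_{n-1,n}\cap V_{n1}=V.
\end{align*}
The subgroups that occur in $T_I$ normalise $A^+$. Hence, by Lemma \ref{Lem_P} and (d),
\begin{align*}
	T_I\psi=P_{A^+}T_IP_{n-1,n}^R\varphi'\in V.
\end{align*}
We conclude from \eqref{conv_T} that $\psi\in V$.
\end{proof}

\section{From multipliers to unitary representations}\label{sec:unit}

In this section, we prove the following.

\begin{prop}\label{Prop_B}
Every $\varphi\in V$ belongs to $B(G)$, and $\|\varphi\|_{B(G)}=\|\varphi\|_\cb$.
\end{prop}

The action of $G$ on $V$ will be extended to $\St_n(\bar{R})$. We do not need to know whether deep congruence subgroups then act almost trivially. It is enough that their commutators do. This is reminiscent of the centrality of the congruence kernel; compare with \cite{KasNik}.

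\subsection{Commutators in congruence subgroups}
For a two-sided ideal $I$ of a ring $S$, consider the symmetric set
\begin{align*}
	Z(I)=\{x_{ji}(s)x_{ij}(r)x_{ji}(-s)\ \mid\ i\neq j,\ r\in I,\ s\in S\}\subseteq\St_n(S).
\end{align*}

\begin{lem}\label{Lem_comm}
There is an integer $b$, depending only on $n\geq 3$, with the following property. If $S$ has stable rank one, $I$ is a two-sided ideal of $S$, and $g,g'$ lie in the kernel of $\St_n(S)\to\GL_n(S/I)$, then $[g,g']$ is a product of $b$ elements of $Z(I)$.
\end{lem}
\begin{proof}
Call an element short if it is a product of elements of $Z(I)$ whose number is bounded in terms of $n$. By Theorem \ref{Thm_ST}, we may compute in $\St(S)$, where the kernel of the map to $\GL(S)$ is central.

If $d\in\St(S)$ maps to a diagonal matrix $\diag(u_1,u_2,\ldots)$, then
\begin{align}\label{diag_act}
	d\,x_{ij}(r)\,d^{-1}=x_{ij}(u_iru_j^{-1}).
\end{align}
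Indeed, this holds up to a central factor, and central factors disappear when we conjugate $x_{ij}(r)=[x_{ik}(r),x_{kj}(1)]$. In particular, $d$ normalises $Z(I)$. Moreover, if $u=1+r$ is invertible and $r\in I$, then
\begin{align}\label{Whi}
	\diag(u,u^{-1})=e_{21}(ru^{-1})\cdot e_{21}(-1)e_{12}(r)e_{21}(1)\cdot e_{12}(-u^{-1}r),
\end{align}
so this matrix has a short lift. The same holds in any two positions.

Let $(a_{ij})$ be the matrix of $g$ and $(c_{ij})$ its inverse. Since $\sum_ic_{ni}a_{in}=1$, there is $t\in S$ such that $a_{nn}+t\sum_{i<n}c_{ni}a_{in}$ is invertible. Here $tc_{ni}\in I$ for $i<n$. Thus row operations with coefficients in $I$ make the last diagonal entry invertible. Further row and column operations with coefficients in $I$ clear the rest of the last column and row. Repeating this, we reach a diagonal matrix congruent to the identity modulo $I$. By \eqref{Whi} and \eqref{diag_act}, we can therefore write
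\begin{align*}
	g=zd,\qquad g'=z'd',
\end{align*}
where $z,z'$ are short, and $d,d'$ map to $\diag(u,1,\ldots,1)$ and $\diag(u',1,\ldots,1)$, with $u,u'\in 1+I$. We have
\begin{align*}
	[g,g']=z\cdot dz'd^{-1}\cdot[d,d']\cdot d'z^{-1}d'^{-1}\cdot z'^{-1},
\end{align*}
so it only remains to show that $[d,d']$ is short.

Let $h$ be a short lift of $\diag(u,u^{-1},1,\ldots,1)$. Then $y=h^{-1}d$ maps to $\diag(1,u,1,\ldots,1)$. By \eqref{diag_act}, $y$ commutes with all $x_{ij}(r)$ such that $i,j\neq 2$. Take a word representing $d'$, and replace every index $i\geq 2$ by $i+1$. The resulting element of $\St(S)$ commutes with $y$ and has the same image in $\GL(S)$ as $d'$, so it differs from $d'$ by a central factor. Hence $y$ commutes with $d'$, and
\begin{align*}
	[d,d']=[hy,d']=h\cdot d'h^{-1}d'^{-1}
\end{align*}
is short.
\end{proof}

\begin{lem}\label{Lem_ab}
Let $\varphi\in V$, $F\subseteq G$ finite, and $\varepsilon>0$. There is a normal subgroup $G_0$ of finite index in $G$ such that
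\begin{align}\label{alm_ab}
	|\varphi(x[g,g']y)-\varphi(xy)|\leq\varepsilon,\quad\forall x\in G,\ \forall y\in F,\ \forall g,g'\in G_0.
\end{align}
\end{lem}
\begin{proof}
Let $E$ be the closure of $V$ in $\ell^\infty(G)$. The group $\mathbf{O}(E)$ of surjective linear isometries is a topological group for the strong operator topology, and Lemma \ref{Lem_rules}(d) gives a homomorphism $G\to\mathbf{O}(E)$. For $\psi\in E$, the map $r\mapsto x_{ij}(r)\psi$ is uniformly continuous for the profinite uniformity of $R$. Hence each $x_{ij}$ extends to a continuous homomorphism $(\bar{R},+)\to\mathbf{O}(E)$. The Steinberg relations persist by density, so the action of $G$ factors through a homomorphism $\theta:\St_n(\bar{R})\to\mathbf{O}(E)$.

Let $U$ be the set of those $T\in\mathbf{O}(E)$ such that $\|Ty\varphi-y\varphi\|_\infty\leq\varepsilon$ for all $y\in F$. Choose a neighbourhood $U_1$ of the identity with $U_1^b\subseteq U$, where $b$ is given by Lemma \ref{Lem_comm}. The maps
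\begin{align*}
	(r,s)\mapsto\theta\big(x_{ji}(s)x_{ij}(r)x_{ji}(-s)\big)
\end{align*}
are continuous on $\bar{R}\times\bar{R}$ and trivial for $r=0$. By compactness, there is an open two-sided ideal $I$ of $\bar{R}$ such that $\theta(Z(I))\subseteq U_1$. Let $G_0$ be the kernel of the map from $G$ to the finite group $\GL_n(\bar{R}/I)$. By Lemmas \ref{Lem_ring} and \ref{Lem_comm}, every commutator of two elements of $G_0$ acts as an element of $U$. This is \eqref{alm_ab}.
\end{proof}

\subsection{Proof of Proposition \ref{Prop_B}}
We imitate the F\o lner sets of a virtually abelian group. The sets that we obtain are almost invariant only up to small displacements, as in the work of Schneider and Thom \cite{SchTho}. They yield representations of a free group, which turns out to be sufficient.

\begin{proof}[Proof of Proposition \ref{Prop_B}]
Let $\varphi\in V$ with $\|\varphi\|_\cb\leq 1$, and take $\xi,\eta$ as in \eqref{fact}, both bounded by $1$. Let $\Sigma$ be a finite generating set of $G$, $\Gamma$ the free group on $\Sigma$, and $q:\Gamma\to G$ the quotient map. Fix integers $\ell,M\geq 1$ and $\varepsilon>0$. Let $G_0$ be given by Lemma \ref{Lem_ab}, with $F$ the ball of radius $\ell$. The set
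\begin{align*}
	\mathcal{C}=\{[g,g']\ \mid\ g,g'\in G_0\}
\end{align*}
is symmetric and invariant under conjugation by $G$.

Let $T$ be a set of representatives of $G/G_0$, and number the elements of $\Sigma\times T$ from $1$ to $N$. If $(s,t)$ has number $j$, write $st=t'\gamma_j$, with $t'\in T$ and $\gamma_j\in G_0$. Put $\Omega=T\times\{0,\ldots,M-1\}^N$, and define $c:\Omega\to G$ by
\begin{align*}
	c(t,k_1,\ldots,k_N)=t\gamma_1^{k_1}\cdots\gamma_N^{k_N}.
\end{align*}
For $s\in\Sigma$, let $\sigma_s$ be the permutation of $\Omega$ that replaces $t$ by $t'$ and adds $1$ modulo $M$ to $k_j$, where $j$ is the number of $(s,t)$. These permutations define an action $\sigma$ of $\Gamma$ on $\Omega$.

If $\omega=(t,k_1,\ldots,k_N)$ and $k_j\neq M-1$, then
\begin{align*}
	c(\sigma_s\omega)\big(s\,c(\omega)\big)^{-1}=t'\big[\gamma_1^{k_1}\cdots\gamma_{j-1}^{k_{j-1}},\gamma_j\big]t'^{-1}\in\mathcal{C}.
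\end{align*}
Thus $c(\sigma_s\omega)\in\mathcal{C}s\,c(\omega)$ outside a proportion $1/M$ of $\Omega$. By the invariance properties of $\mathcal{C}$, the same holds for $s\in\Sigma^{-1}$. Let $w=s_l\cdots s_1\in\Gamma$ have length $l\leq\ell$. Outside a proportion at most $\ell/M$ of $\Omega$, we get
\begin{align*}
	c(\sigma_w\omega)c(\omega)^{-1}=u_ls_l\cdots u_1s_1
\end{align*}
for some $u_1,\ldots,u_l\in\mathcal{C}$. We delete $u_1,\ldots,u_l$, in this order. By \eqref{alm_ab}, each deletion changes the value of $\varphi$ by at most $\varepsilon$. Consequently, the function
\begin{align*}
	\psi(w)=\frac{1}{|\Omega|}\sum_{\omega\in\Omega}\varphi\big(c(\sigma_w\omega)c(\omega)^{-1}\big)
	=\frac{1}{|\Omega|}\sum_{\omega\in\Omega}\big\langle\xi(c(\omega)^{-1}),\eta(c(\sigma_w\omega))\big\rangle
\end{align*}
satisfies $|\psi(w)-\varphi(q(w))|\leq\ell\varepsilon+2\ell/M$ on the ball of radius $\ell$ of $\Gamma$.

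The second expression shows that $\psi$ is a coefficient of the unitary representation of $\Gamma$ on $L^2(\Omega;\mathcal{H})$, for two vectors of norm at most $1$. Since $\ell$, $M$ and $\varepsilon$ are arbitrary, $\varphi\circ q$ is a pointwise limit of functions in the unit ball of $B(\Gamma)$. It therefore defines a functional of norm at most $1$ on $C^*(\Gamma)$. The kernel of $C^*(\Gamma)\to C^*(G)$ is the closed span of the elements $\delta_w-\delta_{w'}$ with $q(w)=q(w')$, and our functional vanishes on it. Hence $\|\varphi\|_{B(G)}\leq 1$. The inequality $\|\varphi\|_\cb\leq\|\varphi\|_{B(G)}$ always holds.
\end{proof}

\section{Property \texorpdfstring{(T${}^*$)}{(T*)} for elementary groups}\label{sec:main}

We can now put the three steps together.

\begin{proof}[Proof of Theorem \ref{Thm_main}]
Composition with a quotient map preserves the mean and does not increase $\|\cdot\|_\cb$, so we may assume that $G=\St_n(R)$. Let $L$ be the subgroup generated by the $x_{ij}(R)$ with $i,j<n$. It normalises $A^+$ and $A^-$, which are both isomorphic to $R^{n-1}$. It acts on them through the standard actions of $\EL_{n-1}(R)$ and $\EL_{n-1}(R^{\mathrm{op}})$ respectively. By Theorem \ref{Thm_Kas}, Proposition \ref{Prop_rate} applies to $L\ltimes A^\pm$. We use it for the pull-backs, along $L\ltimes A^\pm\to G$, of all left translates of a multiplier. This gives finitely supported probability measures $\mu_\pm$ on $LA^\pm$ and $\rho<1$ such that
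\begin{align}\label{est_pm}
	\|\mu_\pm^k(1-P_{A^\pm})\varphi\|_\infty\leq\rho^k\|\varphi\|_\cb,\quad\forall\varphi\in M_0A(G).
\end{align}
By Theorem \ref{Thm_EJ}, after increasing $\rho$, there is also a finitely supported probability measure $\mu_0$ on $G$ satisfying \eqref{gap_B}. Define
\begin{align*}
	\nu_k=\mu_0^k*\mu_+^k*\mu_-^k.
\end{align*}
Its support lies in the ball of radius $Ck$, for some $C$ independent of $k$.

Let $\|\varphi\|_\cb\leq 1$. Since the support of $\mu_-$ normalises $A^-$, we may set
\begin{align*}
	\psi=\mu_+^kP_{A^+}\mu_-^kP_{A^-}\varphi=\mu_+^kP_{A^+}P_{A^-}\mu_-^k\varphi.
\end{align*}
By \eqref{est_pm},
\begin{align*}
	\|\mu_+^k\mu_-^k\varphi-\psi\|_\infty\leq\|\mu_-^k(1-P_{A^-})\varphi\|_\infty+\|\mu_+^k(1-P_{A^+})\mu_-^kP_{A^-}\varphi\|_\infty\leq 2\rho^k.
\end{align*}
Moreover, $\psi\in V$ by Proposition \ref{Prop_V} and Lemma \ref{Lem_rules}(d). Proposition \ref{Prop_B} then gives $\|\psi\|_{B(G)}=\|\psi\|_\cb\leq 1$. As $m(\psi)=m(\varphi)$, we obtain
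\begin{align*}
	\|\nu_k\varphi-m(\varphi)\|_\infty\leq 2\rho^k+\|\mu_0^k\psi-m(\psi)\|_\infty\leq 3\rho^k.
\end{align*}
Evaluating at the identity proves \eqref{main_est}. In particular, $m$ is a norm limit of weak*-continuous functionals, so $G$ has property \Ts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_ub}]
The coefficient $\langle\pi(\cdot)\xi,\eta\rangle$ has norm at most $|\pi|^2\|\xi\|\|\eta\|$, and its mean is $\langle p_\pi\xi,\eta\rangle$ by \cite[Lemma 3.1]{DumVer}. The estimate thus follows from \eqref{main_est}. If $p_\pi=0$, then $\|\pi(\nu_k)\|<1$ for large $k$, so $\pi$ does not have almost invariant vectors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_AP}]
If every finitely generated subring is finite, then $\EL_n(R)$ is locally finite. It is therefore amenable, and it has the AP. If $R_0$ is an infinite, finitely generated subring, then $\EL_n(R_0)$ is an infinite group with property \Ts. It does not have the AP by \cite[Proposition 5.5]{HaKndL}, and the AP passes to subgroups \cite{HaaKra}.
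\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_ex}]
By Golod's theorem \cite{Gol}, there is an infinite dimensional graded algebra $R=\F_p\oplus R_+$, generated by ten elements of degree one, such that any nine elements of $R_+$ generate a nilpotent (non-unital) subalgebra. Every matrix in $M_3(R_+)$ is then nilpotent, so the kernel of $\EL_3(R)\to\SL_3(\F_p)$ is a $p$-group. Thus $\EL_3(R)$ is an infinite torsion group. It is residually finite because the ideals $R_+^k$ have finite index and trivial intersection. It has property \Ts{} by Theorem \ref{Thm_main}.

Every countable group embeds in a finitely generated, nonabelian simple group $\Lambda$; see \cite{Sch}. For $u,v\in\Lambda$, the matrix $\diag([u,v],1,1)$ is the commutator of $\diag(u,u^{-1},1)$ and $\diag(v,1,v^{-1})$, which belong to $\EL_3(\Z[\Lambda])$ by \eqref{Whi}. As $\Lambda$ is perfect, $u\mapsto\diag(u,1,1)$ embeds $\Lambda$ in $\EL_3(\Z[\Lambda])$, and Theorem \ref{Thm_main} applies to this group.
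\end{proof}

\section{Property \texorpdfstring{(T${}^*$)}{(T*)} for simply laced Chevalley groups}\label{sec:ADE}

In this section, we prove Theorem \ref{Thm_ADE}. Type $A$ is covered by Theorem \ref{Thm_main}, so let $\Phi$ be of type $D_l$ ($l\geq 4$), $E_6$, $E_7$ or $E_8$. We denote by $\mathrm{E}_\Phi$ the elementary subgroup of the simply connected Chevalley group. We need three known results about a commutative ring $S$.
\begin{itemize}
	\item If $S$ is finitely generated, then $\St_\Phi(S)$ has property (T) \cite{ErJaKa}.
	\item The kernel of $\St_\Phi(S)\to\mathrm{E}_\Phi(S)$ is central \cite{LaSiVo}.
	\item If $S$ has stable rank one, then $\mathrm{E}_\Phi(S)=U^+U^-U^+U^-$, where $U^\pm$ is the product of the positive (respectively negative) root subgroups \cite{VaSmSu}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{Thm_ADE}]
It suffices to treat $G=\St_\Phi(R)$. For $\alpha\in\Phi$, define $P_\alpha^I$ and $V_\alpha$ as in Section \ref{sec:roots}, and put $V=\bigcap_\alpha V_\alpha$. If $\alpha+\beta\in\Phi$, then $[x_\alpha(r),x_\beta(s)]=x_{\alpha+\beta}(\pm rs)$, and these three root subgroups form a Heisenberg group. If $\alpha+\beta\notin\Phi\cup\{0\}$, then $x_\alpha(R)$ and $x_\beta(R)$ commute. Moreover, every root is a sum of two roots. Nothing else was used in Lemmas \ref{Lem_Heis} and \ref{Lem_rules}. Hence $V$ is $G$-invariant, $P_\alpha^IV_\beta\subseteq V_\beta$ for $\beta\neq-\alpha$, and $V_\alpha\cap V_\beta\subseteq V_{\alpha+\beta}$ whenever $\alpha+\beta\in\Phi$.

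We next check Lemma \ref{Lem_ab}. As in its proof, the action on the closure $E$ of $V$ factors through a homomorphism $\theta:\St_\Phi(\bar{R})\to\mathbf{O}(E)$ that is continuous on each root subgroup. Put $K=\mathrm{E}_\Phi(\bar{R})$, with its topology as a group of matrices. By centrality, the formula $\Theta(g,g')=\theta([\tilde{g},\tilde{g}'])$, where $\tilde{g},\tilde{g}'$ are any lifts, defines a map on $K\times K$. By Lemma \ref{Lem_ring} and the third result above, a fixed product of root elements gives a continuous surjection $\tau:\bar{R}^N\to K$. Then $\tau\times\tau$ is a quotient map of compact spaces, and $\Theta\circ(\tau\times\tau)$ is continuous. So $\Theta$ is continuous, and \eqref{alm_ab} holds for a deep enough congruence subgroup $G_0$. The proof of Proposition \ref{Prop_B} now shows that $V\subseteq B(G)$ isometrically.

Let $\Pi$ consist of the simple roots and the lowest root. No two elements of $\Pi$ are opposite. Every root is obtained from an element of $\Pi$ by adding simple roots one at a time, without leaving $\Phi$. Therefore $V=\bigcap_{\alpha\in\Pi}V_\alpha$. The extended Dynkin diagram is a tree with three or four leaves, and it is the union of two paths $\Pi_1,\Pi_2$, each with at least three vertices. The subgroup $H_i$ generated by the $x_{\pm\alpha}(R)$, $\alpha\in\Pi_i$, is a quotient of $\St_{|\Pi_i|+1}(R)$. For every multiplier $\varphi$, we have $P_{H_2}\varphi\in V_\alpha$ for all $\alpha\in\Pi_2$. Hence
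\begin{align*}
	\psi=P_{H_1}P_{H_2}\varphi=P_{H_1}\Big(\prod_{\alpha\in\Pi_1}P_\alpha^R\Big)P_{H_2}\varphi\in V,
\end{align*}
for any order of the product.

Fix $\varepsilon>0$. By Theorem \ref{Thm_main} and \eqref{def_P}, there are finitely supported probability measures $\mu_i$ on $H_i$ such that $\|\mu_i\varphi-P_{H_i}\varphi\|_\infty\leq\varepsilon\|\varphi\|_\cb$ for all $\varphi\in M_0A(G)$. By property (T), there is a finitely supported probability measure $\mu_0$ such that $\|\mu_0f-m(f)\|_\infty\leq\varepsilon\|f\|_{B(G)}$ for all $f\in B(G)$. Since $\|\psi\|_{B(G)}\leq\|\varphi\|_\cb$ and $m(\psi)=m(\varphi)$, we get
\begin{align*}
	\|\mu_0\mu_1\mu_2\varphi-m(\varphi)\|_\infty\leq\|\mu_1\mu_2\varphi-\psi\|_\infty+\|\mu_0\psi-m(\psi)\|_\infty\leq 3\varepsilon\|\varphi\|_\cb.
\end{align*}
Thus $G$ has property \Ts.
\end{proof}

\end{document}
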